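\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem*{reftheorem}{Theorem}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{conj}{Conjecture}
\newtheorem{ML}{Main Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}

\title{Large fibers in Riemannian manifolds of small volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
On any closed manifold of dimension $n \ge 3$, we construct metrics with volume and diameter at most 1 whose $k$-dimensional widths are arbitrarily large for all $1 \le k \le n-1$. The lower bounds apply to families of mod 2 cycles and to fibers of continuous maps. The case $k=1$ disproves a conjecture of Guth about maps from the 3-torus to the plane.
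\end{abstract}

\maketitle

We ask whether a Riemannian manifold of small volume can always be cut into small slices. A flat rectangular 3-torus shows what one might hope for. Project it along its shortest side onto a 2-torus, and then fold the 2-torus onto a rectangle. The result is a map to the plane whose fibers have length at most $4 \Vol^{1/3}$. In his ICM address \cite{Gu3}, Guth proposed, as a ``naive conjecture'', that the flatness is irrelevant.

\begin{conj} (Guth) There is a constant $C$ so that, for every Riemannian metric $g$ on $T^3$, there is a continuous map $f: T^3 \rightarrow \R^2$ all of whose fibers have length at most $C \Vol(T^3,g)^{1/3}$.
\end{conj}

The same question makes sense for $k$-dimensional fibers in any closed $n$-manifold. Our first theorem says that the answer is always negative when $n \ge 3$, even if we bound the diameter as well as the volume.

\begin{thmone} Let $M$ be a closed connected smooth manifold of dimension $n \ge 3$, and let $A > 0$. There is a smooth Riemannian metric $g$ on $M$, with volume at most 1 and diameter at most 1, so that the following holds for each $1 \le k \le n-1$. Every continuous map $f: M \rightarrow \R^{n-k}$ has a fiber whose $k$-dimensional Hausdorff measure is at least $A$.
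\end{thmone}

In minimax theory, one uses families of cycles in place of fibers. The cycles in a family may cross each other and cancel, so they have more ways to be small. We use the language of Guth's paper \cite{Gu2}. Let $Z(k,M)$ be the space of mod 2 flat $k$-cycles in $M$, and let $a(k,M) \in H^{n-k}(Z(k,M), \mathbb{Z}_2)$ be its fundamental cohomology class. A family $F$ sweeps out $M$ if $F^* a(k,M) \not= 0$. The $k$-width of $(M,g)$ is the following infimum over all such families.
$$\V_k(M,g) := \inf_F \sup_{C \in F} \textrm{Volume}(C).$$

\begin{thmtwo} The metric $g$ in Theorem 1 can be chosen so that, in addition, $\V_k(M,g) \ge A$ for each $1 \le k \le n-1$.
\end{thmtwo}

To put these theorems in context, we recall what is known about the width-volume inequality $\V_k \le C \Vol^{k/n}$. Guth proved it for bounded open sets in $\R^n$, for every $k$ \cite{Gu1}. Balacheff and Sabourau proved it for closed surfaces, with a constant depending on the genus \cite{BS}. In particular, Theorem 2 is false for $n=2$. For high cup powers of $a(k,M)$, the volume even determines the minimax values asymptotically. This is the Weyl law, which is now known for all $k$ (\cite{LMN}, \cite{GL}, \cite{St}, \cite{We}).

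For $k=1$, two theorems come close to Guth's conjecture. Every closed Riemannian $n$-manifold maps to an $(n-1)$-dimensional complex with fibers of {\it diameter} at most $C(n) \Vol^{1/n}$ \cite{Gu4}. For $n \ge 3$, Nabutovsky, Rotman, and Sabourau found sweepouts by 1-cycles in which each {\it connected curve} has length at most $C(n) \Vol^{1/n}$ \cite{NRS}. By Theorem 2, there is no such bound for the total length.

In the negative direction, the inequality is known to fail for hypersurfaces when $n \ge 3$ (see \cite{Gu1}, \cite{Gu3}, \cite{PS}). The theory of higher expanders gives large fibers in higher codimension, for certain sequences of complexes and high-dimensional manifolds whose topology varies (\cite{G2}, \cite{BaS}, \cite{FL}). The earlier result closest to ours is due to Alshawa and Cheng \cite{AC}. They built 3-spheres of volume and diameter less than 1 that cannot be swept out by short closed curves. In their families each member is a single closed curve, whereas a fiber or a 1-cycle may split and recombine. As far as I know, no counterexample for fibers or for cycles was known with $k=1$ on any fixed manifold.

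We now describe the proof in the case $n=3$, $k=1$. The main idea is the bend-and-cancel construction of \cite{Gu2}. Guth takes parallel planes in general position and pushes them into the skeleton of a lattice. By general position, each plane lands in the skeleton except in a bounded number of cubes. He uses this to prove upper bounds for minimax volumes. We use it to prove lower bounds, by putting a metric on the space that {\it parametrizes} the planes.

Consider the unit lattice in the 4-dimensional cube $[0,L]^4$, and bend a family of parallel lines into its 1-skeleton. The family is parametrized by a 3-ball. A typical bent line is a path of edges. When the parameter crosses one of a certain collection of walls, the path jumps across a unit square. We give the 3-ball a metric in which crossing a wall costs length 1. A curve of length $W$ in the ball then traces out a surface of area about $W$ in the cube. Any sweepout of the cube contains a surface of area at least about $L^2$, so the ball has 1-width at least about $L^2$.

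Next we estimate the volume of the ball. It has one cell of unit size for each line which is as degenerate as general position permits. There are about $L^4$ lines whose bent version cuts through a 4-cube, about $L^5$ that cut through a 3-cube and a square, and about $L^6$ that cut through three squares. Since $L^6 = (L^2)^3$, we have gained nothing so far.

The cancellation comes from forgetting the part of each path that lies in the 1-skeleton. This identifies opposite faces in each cell of the third kind, and the cell becomes a 3-torus. A torus is a cycle, so we may subtract it. What remains is a 3-cycle of volume about $L^5$, which still has 1-width at least about $L^2$.

This 3-cycle has complicated topology. To return to $M$, we make it simply connected by attaching disks, and we represent the cycle by a map from $M$. The disks have no volume, so we are free to make them enormous. A family of short 1-cycles cannot pass over an enormous disk, and therefore the disks do not help to sweep out. Finally we reduce the diameter by adding shortcuts, which we block in a similar way using spheres constructed by Liokumovich \cite{L}.

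The proof says nothing about the length of a single connected component of a fiber. I do not know whether every closed Riemannian $n$-manifold maps to an $(n-1)$-dimensional complex with fibers of length at most $C(n) \Vol^{1/n}$.

\vskip3pt

Here is the plan of the paper. Section 1 reduces both theorems to an estimate for complexes of cycles. Section 2 contains the lower bound in the lattice. In Section 3 we carry out the bending and the cancellation. In Section 4 we transplant the resulting cycle to $M$. In Section 5 we control the diameter and finish the proofs.

\vskip3pt

Notation: Chains have coefficients in $\mathbb{Z}_2$ unless we call them integral. We always write $q = n-k$. The mass of a flat chain $T$ is $|T|$, and its mass in a set $U$ is $|T|_U$. The number of cells in a cellular chain $c$ is $\|c\|$. The positive constants $c(n)$ and $C(n)$ may change from line to line.

\section{Complexes of cycles}

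In this section, we define a discrete version of the width and compare it with the quantities in Theorems 1 and 2. We work with flat chains of finite mass, as in \cite{F}.

Following Almgren \cite{A} and Section 1 of \cite{Gu2}, a complex of $k$-cycles parametrized by a finite simplicial complex $Y$ assigns a $(k+j)$-chain $T(\Delta)$ to each $j$-simplex $\Delta$ of $Y$, in such a way that $\partial T(\Delta) = T(\partial \Delta)$. For a vertex $v$, this means that $T(v)$ is a cycle.

We call a complex of $k$-cycles in $M$ a {\it sweepout of type $(W, \delta)$} if it obeys three rules.

Rule 1. $Y$ is connected, and $T(v_0) = 0$ for some vertex $v_0$.

Rule 2. $Y$ has dimension $q$, the sum $[Y]$ of its $q$-simplices is a cycle, and $T([Y]) = [M]$.

Rule 3. $|T(v)| \le W$ for each vertex, and $|T(\Delta)| \le \delta$ for every other simplex.

We define $\W_k(M,g)$ to be the infimum of the numbers $W$ for which there are sweepouts of type $(W, \delta)$ for all $\delta > 0$.

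\begin{lemma} $\W_k(M,g) \le 2 \V_k(M,g)$.
\end{lemma}

\proof Suppose that $F$ sweeps out $M$ with cycles of volume at most $W$. The class $a(k,M)$ is defined by approximating families with complexes of cycles (\cite{Gu2}, Section 1 and Appendix 3). For any small $\delta$, this definition provides a complex of cycles $T$ and a $q$-cycle $y$ with $T(y) = [M]$, where $|T(v)| \le W + \delta$ for vertices and $|T(\Delta)| \le \delta$ for other simplices. Each connected component of $y$ is sent to $0$ or to $[M]$. Let $Y$ be a component that is sent to $[M]$. Pick a vertex $v_0$ of $Y$, and replace $T(v)$ by $T(v) + T(v_0)$ at every vertex. The result is a sweepout of type $(2W + 2 \delta, \delta)$. \endproof

The fibers of a continuous map need not be cycles. Gromov showed that filling arguments nevertheless apply to their Hausdorff measure (\cite{G1}; see also \cite{AHK}). We need a version in which the constant does not depend on the metric, so we give a proof.

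\begin{lemma} Suppose that $f: M \rightarrow \R^q$ is continuous, that $W > 0$, and that each fiber of $f$ has $k$-dimensional Hausdorff measure at most $W$. Then $\W_k(M,g) \le C(n) W$.
\end{lemma}

\proof Choose $s > 0$ so small that all balls of radius $10s$ in $M$ are 2-bilipschitz to Euclidean balls. Let $N \subset M$ be a maximal $s$-separated set. Given $x \in M$ and a vector of weights $b \in [0,s]^N$, we say that $u \in N$ is a {\it winner} for $(x,b)$ if it minimizes $d(x,u) + b_u$. Every winner lies within $2s$ of $x$.

Let $E \subset M$ be compact, let $0 \le j \le q$, and let $b^0, ..., b^j$ be weight vectors. We let $\nu_j(E)$ be the number of sets $\sigma \subset N$ with $k+j+1$ elements that have the following property: for some $x \in E$ and some $b$ in the convex hull of the $b^i$, every point of $\sigma$ is a winner for $(x,b)$.

Suppose that the $b^i$ are independent and uniformly distributed, and that $E$ has diameter at most $\rho$, where $0 < \rho \le s$. We claim that $\nu_j(E)$ has expected value at most $C(n) (\rho/s)^k$. Fix $x_0 \in E$. There are at most $C(n)$ candidates for $\sigma$. The standard $j$-simplex has a $(\rho/s)$-net with at most $C(n) (s/\rho)^j$ points. If $\sigma$ is counted, then for some point $(t_0, ..., t_j)$ of this net, the numbers
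$$d(x_0,u) + \sum_i t_i b^i_u, \qquad u \in \sigma,$$
all lie within $C(n) \rho$ of each other. For a fixed point of the net, these $k+j+1$ numbers are independent. Each has density at most $(j+1)/s$, because some $t_i$ is at least $1/(j+1)$. So this event has probability at most $C(n) (\rho/s)^{k+j}$. Summing over the net proves the claim.

Each fiber $f^{-1}(y)$ is covered by finitely many open sets with diameters at most $\rho_i \le s$, where $\sum \rho_i^k \le C(n) W$. The same sets cover the preimage of a neighborhood of $y$. Now take a standard periodic triangulation of $\R^q$, and let $f'$ be a generic PL approximation of $f$. If the triangulation is fine enough and the approximation is close enough, then each set $f'^{-1}(\Delta)$ is contained in one of our covers. Since $\nu_j$ is subadditive, $\nu_j(f'^{-1}(\Delta))$ has expected value at most $C(n) W s^{-k}$.

Assign independent uniform weight vectors to the vertices of the triangulation. For a $j$-simplex $\Delta$, compute $\nu_j(f'^{-1}(\Delta))$ using the weights at the vertices of $\Delta$. We want the following to hold for all $\Delta$ at once.
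\begin{equation} \label{count}
\nu_j(f'^{-1}(\Delta)) \le C(n) W s^{-k}.
\end{equation}
Only finitely many simplices have non-empty preimage, and each simplex shares a vertex with at most $d = d(n)$ others. By Markov's inequality, we can choose the constant so that (\ref{count}) fails for a given $\Delta$ with probability at most $1/(4d)$. The Lov\'asz local lemma \cite{EL} then gives a choice of weights for which it never fails. We extend these weights linearly to a map $b: \R^q \rightarrow [0,s]^N$.

Since $f'$ is generic, $f'^{-1}(\Delta)$ is a PL chain of dimension $k+j$ with boundary $f'^{-1}(\partial \Delta)$. Take a very fine triangulation of $M$ in which all these chains are simplicial. Label each vertex $x$ by a winner $\lambda(x)$ for $(x, b(f'(x)))$. Being a winner is a closed condition. So by compactness, if the triangulation is fine enough, then whenever a $(k+j)$-simplex of $f'^{-1}(\Delta)$ has distinct labels, its set of labels is counted in (\ref{count}).

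Embed $M$ isometrically in a Euclidean space. Extend $\lambda$ linearly over each simplex, and compose with the nearest point projection to $M$. For small $s$, we get a Lipschitz map $\lambda: M \rightarrow M$ homotopic to the identity. Define $T(\Delta) = \lambda_\# f'^{-1}(\Delta)$. A simplex with a repeated label contributes zero. Any other simplex contributes a chain of mass at most $C(n) s^{k+j}$ that depends only on its set of labels. After cancelling repetitions mod 2, we get
$$|T(\Delta)| \le C(n) W s^j.$$
Finally, let $Y$ be a large cube in $\R^q$ with its boundary coned off, and set $T=0$ on the cone. Then $T$ is a sweepout, and $s$ can be taken as small as we like. \endproof

\section{Lower bounds in a lattice}

Let $L$ be a positive integer, and let $X$ be the cube $[0,L]^{n+1}$ divided into unit cubes. We write $C_j(X, \partial X)$ for the relative cellular chains, and $[X]$ for the sum of all the unit cubes. In this section we give a cellular version of Gromov's lower bound for the width (\cite{G1}, and Section 2 of \cite{Gu2}).

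\begin{lemma} If $j \le n$, then every cycle $c \in C_j(X, \partial X)$ bounds a chain with at most $(n+1) L \|c\|$ cells.
\end{lemma}

\proof We begin with the relative chains of the interval $[0,L]$. Fix $b \in \{1, ..., L\}$. Let $h_b$ send a vertex $a$ to $[0,a]$ if $a < b$ and to $[a,L]$ if $a \ge b$, and let it send edges to zero. Let $p_b$ send the edge $[b-1,b]$ to $[0,L]$ and all other cells to zero. Then $\partial h_b + h_b \partial = 1 + p_b$. On $X$ we define
$$H = \sum_{i=1}^{n+1} p_{b_1} \otimes ... \otimes p_{b_{i-1}} \otimes h_{b_i} \otimes 1 \otimes ... \otimes 1.$$
Then $\partial H + H \partial = 1 + p_{b_1} \otimes ... \otimes p_{b_{n+1}}$. The last term vanishes below the top dimension, so $\partial H c = c$. For any cell $e$ of the interval, $\|h_b e\| \le L$, and the average of $\|p_b e\|$ over $b$ is at most 1. So the average of $\|Hc\|$ over all choices of the $b_i$ is at most $(n+1) L \|c\|$. \endproof

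\begin{prop} Let $c$ be a complex of $(k+1)$-cycles with values in $C_*(X, \partial X)$, parametrized by a $q$-dimensional complex $Y$. Suppose that $[Y]$ is a cycle and that $c([Y]) = [X]$. Then $\|c(\Delta)\| \ge c(n) L^{k+1}$ for some simplex $\Delta$.
\end{prop}

\proof Let $W$ be the maximum of $\|c(\Delta)\|$. By induction on $j < q$, Lemma 2.1 gives a chain $e(\Delta)$ for each $j$-simplex, with
$$\partial e(\Delta) = c(\Delta) + e(\partial \Delta), \qquad \|e(\Delta)\| \le C(n) L^{j+1} W.$$
If $\Delta$ is a $q$-simplex, then $c(\Delta) + e(\partial \Delta)$ is a relative $(n+1)$-cycle, so it equals $0$ or $[X]$. The sum of these cycles is $c([Y]) = [X]$. Hence one of them is $[X]$, and $L^{n+1} \le C(n) L^q W$. \endproof

\section{Families of bent lines}

The goal of this section is to build an $n$-dimensional cycle which is as hard to sweep out as the $(n+1)$-dimensional cube $X$. The exponent of $L$ below is smaller than $\frac{n}{k}(k+1)$ by $1/k$, and this gap is the source of our examples.

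\begin{ML} Fix $1 \le k \le n-1$. There is a finite $n$-dimensional simplicial complex $P$, and an integral $n$-cycle $z$ in $P$ which is a sum of at most $C(n) L^{n + \frac{n-1}{k}}$ oriented simplices, together with linear maps $\Theta: C_j(P) \rightarrow C_{j+1}(X, \partial X)$ for $k \le j \le n$, obeying the following conditions.

1. $\partial \Theta = \Theta \partial$ on chains of dimension at least $k+1$.

2. $\| \Theta c \| \le C(n) \|c\|$.

3. $\Theta$ sends the mod 2 reduction of $z$ to $[X]$.
\end{ML}

We begin with a combinatorial description of the bent lines. Let $e_1, ..., e_{n+1}$ be the standard basis of $\R^{n+1}$, and let $V$ be the hyperplane $\sum y_i = 0$. For each $1 \le i \le n+1$, choose numbers $s_{i,1} < ... < s_{i,L}$, so that all $(n+1)L$ numbers are linearly independent over $\mathbb{Q}$. For $y \in V$, the line $t \mapsto (t - y_1, ..., t - y_{n+1})$ crosses the hyperplane $x_i = s_{i,a}$ at the time
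$$t_{i,a}(y) = y_i + s_{i,a}.$$
We call the pair $(i,a)$ an {\it event} with direction $i$. The bent line starts at the origin of $X$, and takes a unit step in direction $i$ at each event with direction $i$.

The equations $t_{i,a} = t_{j,b}$, for $i \not= j$, define an arrangement of hyperplanes in $V$. On each open face $F$ of the arrangement, the events fall into a fixed sequence of {\it blocks} of simultaneous events. The events in a block $B$ have distinct directions, which form a set $I(B)$. At the time of $B$, the bent line passes from a lattice point $x$ to $x + \sum_{i \in I(B)} e_i$. These two points are opposite corners of a lattice face of dimension $|B|$. In this way, $F$ determines a sequence of lattice faces leading from the lowest corner of $X$ to the highest one. We call such a sequence a {\it staircase}, and we call its faces {\it steps}.

For a set of directions $I$, the permutohedron $\Pi_I$ is the Minkowski sum of the segments $[-\frac12, \frac12] (e_i - e_j)$ over all $i<j$ in $I$. It has dimension $|I| - 1$. Its faces correspond to the ordered partitions $(I_1, ..., I_r)$ of $I$, and each face is a translate of the corresponding product $\Pi_{I_1} \times ... \times \Pi_{I_r}$. If $Q$ is a lattice face with directions $I$, we write $\Pi_Q = \Pi_I$. The faces of $\Pi_Q$ then correspond to the staircases leading from the lowest corner of $Q$ to its highest corner. If $Q$ is an edge, then $\Pi_Q$ is a point.

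\begin{lemma} For each face $F$, the linear spans of the polytopes $\Pi_{I(B)}$ are independent, and $F$ has codimension $\sum_B (|B| - 1)$. The arrangement has at most $C(n) L^{n+r}$ vertices at which exactly $r$ blocks contain more than one event.
\end{lemma}

\proof Connect the events in each block by a tree. An edge from $(i,a)$ to $(j,b)$ gives a vector $e_i - e_j$, and an equation $y_i - y_j = s_{j,b} - s_{i,a}$ that holds on $F$. If these vectors were dependent, there would be a relation among them with integer coefficients. It would give an integer relation among the numbers $s_{i,a}$, which is non-trivial because our edges form a forest. So the vectors are independent, and the first sentence follows. At a vertex, $\sum (|B|-1) = n$, so the $r$ non-trivial blocks contain $n+r$ events altogether. These blocks determine the vertex. \endproof

Now we pass to the dual tiling, as in de Bruijn's multigrid method \cite{dB}. Consider the convex piecewise-linear function $\frac12 \sum |t_{i,a} - t_{j,b}|$ on $V$, where the sum runs over $i<j$ and all $a,b$. Let $G_F$ be its subdifferential at a point of $F$. By Legendre duality, the polytopes $G_F$ are the cells of a subdivision of a convex $n$-dimensional polytope $G$. The correspondence $F \mapsto G_F$ reverses incidence, and $G_F$ lies in $\partial G$ exactly when $F$ is unbounded. The cell $G_F$ is a translate of $\sum_B \Pi_{I(B)}$. By Lemma 3.1 this sum is direct, and so we can write
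$$G_F = \prod_Q \Pi_Q,$$
where $Q$ runs over the steps in the staircase of $F$. Passing to a face of $G_F$ amounts to replacing each step by a staircase inside it.

The next move is to forget the part of each staircase that lies in the $k$-skeleton or in the boundary. We call a lattice face {\it active} if it has dimension at least $k+1$ and is not contained in $\partial X$. Note that every face of an inactive face is inactive.

We define a finite CW complex $P_0$. It has one cell for each word $w = (Q_1, ..., Q_r)$ of active faces with $\sum (\dim Q_l - 1) \le n$. The cell is the polytope $\Pi_w = \Pi_{Q_1} \times ... \times \Pi_{Q_r}$, and the empty word gives a basepoint. A face of $\Pi_w$ is obtained by replacing each $Q_l$ with a staircase inside it, and this face is the product of the permutohedra of all the new steps. Deleting the inactive steps leaves a word $w'$. We glue the face to $\Pi_{w'}$ by the projection that omits the inactive factors. The gluings are consistent, since an inactive step has no active faces. (This complex is a variant of Milgram's model for a loop space \cite{M}.)

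The same projections define a cellular map $\Phi: G \rightarrow P_0$. It sends $\partial G$ to the basepoint. Indeed, if $F$ is unbounded, then some difference $y_j - y_i$ is unbounded above on $F$, so all the events with direction $i$ come before all the events with direction $j$. Then every step lies in $\{x_j = 0\}$ or in $\{x_i = L\}$. Therefore $z_0 = \Phi_\# [G]$ is an integral cellular $n$-cycle. An $n$-cell $G_F$ contributes one cell to $z_0$, with a sign, if each of its inactive steps is an edge. Otherwise it contributes zero.

We define $\Theta_0: C_j(P_0) \rightarrow C_{j+1}(X, \partial X)$ by sending each one-letter word $(Q)$ to $Q$, and all other words to zero.

\begin{lemma} We have $\partial \Theta_0 = \Theta_0 \partial$ in dimensions at least $k+1$, and $\Theta_0 z_0 = [X]$ mod 2.
\end{lemma}

\proof Let $w$ be a word of dimension at least $k+1$. A facet of $\Pi_w$ comes from splitting one letter into two steps $Q', Q''$. It contributes to the cellular boundary of $w$ exactly when each of $Q', Q''$ is either active or an edge. We have to find the contributions that are one-letter words.

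If $w = (Q)$, then they occur when one step is an edge and the other is an active facet of $Q$. Each facet of $Q$ arises from exactly one splitting. These facets have dimension at least $k+1$, so the active ones are those not contained in $\partial X$. Hence $\Theta_0 \partial w = \partial Q$.

If $w$ has two letters, then both $Q'$ and $Q''$ must be edges, and the letter that we split is a square. A square splits in two ways, and the two contributions cancel. If $w$ has more than two letters, then no one-letter words occur. In these cases $\Theta_0 \partial w = 0 = \partial \Theta_0 w$.

The one-letter words of dimension $n$ are the unit cubes $\prod [a_i - 1, a_i]$. Such a cube is a step for exactly one point of $V$, the one where all the times $t_{i,a_i}$ agree. So each cube appears in $z_0$ with coefficient $\pm 1$. \endproof

Now we do the cancellation. We call an $n$-dimensional word a {\it crossing} if all of its letters have dimension exactly $k+1$. Crossings exist only when $k$ divides $n$.

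\begin{lemma} Let $z_1$ be the chain obtained by deleting all the crossings from $z_0$. Then $z_1$ is an integral cycle, it is a sum of at most $C(n) L^{n + \frac{n-1}{k}}$ oriented cells, and $\Theta_0 z_1 = [X]$ mod 2.
\end{lemma}

\proof If we split a letter of a crossing, then both steps are inactive. When $k \ge 2$, they cannot both be edges, so no facet contributes to the boundary. When $k=1$, the cell is an $n$-cube, and opposite facets are identified by translation, so they cancel over the integers. In both cases each crossing is an integral cycle. Hence $z_1$ is a cycle. A crossing has $n/k \ge 2$ letters, so deleting it does not affect $\Theta_0 z_0$.

Suppose that an $n$-cell of $G$ contributes a word with $r$ letters to $z_1$. Each letter adds at least $k$ to the dimension, and some letter adds at least $k+1$. Therefore $rk + 1 \le n$. All the other steps are edges. By Lemma 3.1, there are at most $C(n) L^{n + \frac{n-1}{k}}$ such cells. \endproof

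\proof[Proof of Main Lemma 1] It remains to replace $P_0$ by a simplicial complex. Subdivide each polytope $\Pi_w$ barycentrically, ordering the vertices of each simplex by the dimensions of the corresponding faces. This turns each oriented cell of $P_0$ into an integral singular chain with at most $C(n)$ simplices.

This operation commutes with the boundary. To check it, we need to see that a facet contributes zero if its gluing map omits a factor $\Pi_Q$ of positive dimension. Exchanging two coordinates in that factor is a symmetry of the subdivided facet. It reverses the orientation and does not change the gluing map. So the contribution of the facet is equal to its own negative, and it vanishes.

Thus the class of $z_1$ is represented by an integral singular cycle with at most $C(n) L^{n + \frac{n-1}{k}}$ simplices, each lying in a closed cell. We glue these simplices along cancelling pairs of faces, and we subdivide barycentrically twice. This gives a simplicial complex $P$, an integral cycle $z$ of the required size, and a map $\psi: P \rightarrow P_0$ that takes the class of $z$ to the class of $z_1$.

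Working one skeleton at a time, we homotope $\psi$ to a cellular map, keeping the image of each simplex in the smallest subcomplex that contained it before. This subcomplex has at most $C(n)$ cells. So $\| \psi_\# c \| \le C(n) \|c\|$ for mod 2 chains. Since $P_0$ has no $(n+1)$-cells, $\psi_\# z = z_1$. We take $\Theta = \Theta_0 \psi_\#$. \endproof

\section{Metrics with small volume}

In this section we transplant the cycle $z$ to the manifold $M$. We will pull back a metric from a complex, using the fact that cells of dimension less than $n$ cost no volume. This technique comes from systolic geometry (\cite{B}, \cite{BK}). A smooth positive semi-definite quadratic form on $M$ will be called a {\it degenerate metric}. Its volume is defined by the usual formula.

\begin{ML} Suppose that $n \ge 3$ and $1 \le k \le n-1$. For each $L$ there is a degenerate metric $h$, supported in any given ball of $M$, with volume at most $C(n) L^{n + \frac{n-1}{k}}$, so that every Riemannian metric $g \ge h$ obeys the following inequality.
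$$\W_k(M,g) \ge c(n) L^{k+1}.$$
\end{ML}

We need the deformation theorem of Federer and Fleming (\cite{FF}; see \cite{F} for mod 2 coefficients), in its form for simplicial complexes.

\begin{reftheorem} (Federer, Fleming) Let $K$ be a finite $n$-dimensional simplicial complex made of regular unit simplices, and let $P$ be a subcomplex. Let $T$ be a $j$-chain in $K$, $1 \le j \le n$, whose boundary is simplicial. Then there is a simplicial $j$-chain $T'$ and a $(j+1)$-chain $S$ with $\partial S = T + T'$, so that
$$|T'|_U + |S|_U \le C(n) |T|_U$$
both for $U = K$ and for $U = K - P$.
\end{reftheorem}

This is what the usual proof gives. One projects radially from a suitable point in each simplex of dimension greater than $j$, starting with the top dimension. Each projection multiplies the mass in that open simplex by at most $C(n)$, and moves it only into the faces of that simplex. For this reason the constant does not depend on $K$, and no mass ever moves from $P$ to $K-P$.

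\proof[Proof of Main Lemma 2] Take $P$, $z$, and $\Theta$ from Main Lemma 1. Let $K'$ be the $(n-1)$-skeleton of the full simplex on the vertices of $P$, and let $K = P \cup K'$. We make every simplex a regular unit simplex. The complex $K'$ is $(n-2)$-connected. Since $n \ge 3$, the Hurewicz theorem gives $\pi_{n-1}(K') = H_{n-1}(K', \mathbb{Z})$.

First we construct a map $\pi: M \rightarrow K$. Write $z = \sigma_1 + ... + \sigma_N$ as a sum of oriented simplices. Choose a coordinate cube $B$ in the given ball, and choose disjoint closed linear $n$-simplices $A_1, ..., A_N$ in the interior of $B$. Let $\pi$ map $A_i$ linearly onto $\sigma_i$, preserving orientation, and let $\pi$ send $\partial B$ and $M - B$ to a vertex. We want to extend $\pi$ over the rest of $B$ with values in $K'$. The only obstruction is the sum of the classes $[\partial \sigma_i]$ in $\pi_{n-1}(K')$, and it vanishes because $\partial z = 0$. By relative simplicial approximation, we can assume that $\pi$ is linear on each simplex of a triangulation of $B$ in which the $A_i$ are subcomplexes. By construction, $\pi_\# [M] = z$ mod 2.

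Next we define $h$. Let $\Lambda \ge 1$ be a large number, to be chosen below. Let $h_0$ be the pullback of the metric of $K$ on the simplices $A_i$, and $\Lambda^2$ times this pullback elsewhere. Outside the $A_i$, the map $\pi$ has rank at most $n-1$. So $h_0$ has volume at most $C(n) N$, no matter how large $\Lambda$ is.

The form $h_0$ is constant on each $n$-simplex of $B$, and we have to smooth it. Let $h_1$ be a constant form on our chart that dominates all of these finitely many forms. Let $\phi: M \rightarrow [0,1]$ be a smooth function, supported in the chart and in the given ball, and equal to 1 near the $(n-1)$-skeleton of $B$. We define $h = (1 - \phi) h_0 + \phi h_1$. If the support of $\phi$ has small enough measure, then $h$ still has volume at most $C(n) N$. For any metric $g \ge h$, the map $\pi$ is 1-Lipschitz. It is also locally $\Lambda^{-1}$-Lipschitz on the complement of the $A_i$, and this complement contains $\pi^{-1}(K - P)$.

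Now suppose that $T$ is a sweepout of $(M,g)$ of type $(W, \delta)$, where $\delta \le W \le L^{k+1}$. For each simplex $\Delta$ of $Y$ we have
$$|\pi_\# T(\Delta)| \le W, \qquad |\pi_\# T(\Delta)|_{K-P} \le W / \Lambda.$$
By induction on the dimension of $\Delta$, we choose simplicial chains $c(\Delta)$ and chains $S(\Delta)$ with
$$\partial S(\Delta) = \pi_\# T(\Delta) + S(\partial \Delta) + c(\Delta).$$
To do so, we apply the deformation theorem to $\pi_\# T(\Delta) + S(\partial \Delta)$, whose boundary is the simplicial chain $c(\partial \Delta)$. There are $q+1$ stages, so we get
$$\| c(\Delta) \| \le C(n) W, \qquad |c(\Delta)|_{K-P} \le C(n) L^{k+1} / \Lambda.$$
We choose $\Lambda$ so that the last quantity is less than the volume of any simplex of $K$. Then every $c(\Delta)$ lies in $P$.

So $c$ is a complex of $k$-cycles in $P$, and $c(v_0) = 0$. Since $K$ supports no non-zero $(n+1)$-chains, $c([Y]) = \pi_\# [M] = z$ mod 2. Now apply $\Theta$. For any vertex $v$, there is an edge path $\gamma$ from $v_0$ to $v$. Then $\Theta c(v) = \Theta \partial c(\gamma) = \partial \Theta c(\gamma)$, so $\Theta c(v)$ is a cycle. Therefore $\Theta c$ is a complex of $(k+1)$-cycles in $(X, \partial X)$, with $\Theta c([Y]) = [X]$ and $\| \Theta c(\Delta) \| \le C(n) W$. By Proposition 2.1, $W \ge c(n) L^{k+1}$. \endproof

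\begin{prop} If $n \ge 3$, then for each $L$ there is a Riemannian metric $g$ on $M$ with volume at most $1/2$, so that $\W_k(M,g) \ge c(n) L^{1/n}$ for all $1 \le k \le n-1$.
\end{prop}

\proof For each $k$, Main Lemma 2 gives a degenerate metric $h_k$, and we can put these in disjoint balls. Multiply the lengths in $h_k$ by the factor
$$\mu_k = c(n) L^{-1 - \frac{n-1}{nk}},$$
where the constant is chosen so that $\mu_k^2 h_k$ has volume at most $1/(2n)$. Let $g$ be the sum of $\sum_k \mu_k^2 h_k$ and a very small multiple of some Riemannian metric. Then $g$ has volume at most $1/2$, and
$$\W_k(M,g) \ge c(n) \mu_k^k L^{k+1} \ge c(n) L^{1/n}.$$ \endproof

\section{Metrics with small diameter}

Proposition 4.1 and Lemma 1.2 already disprove the conjecture in the introduction. In this section we show that the diameter can be made small at almost no cost.

\begin{ML} Suppose that $n \ge 3$, that $W > 0$, and that $\W_k(M,g) > 2W$ for all $1 \le k \le n-1$. Then for each $\epsilon > 0$ there is a Riemannian metric $g'$ with diameter at most $100 \epsilon$ and volume at most $\Vol(M,g) + \epsilon$, so that $\W_k(M,g') \ge W$ for all $1 \le k \le n-1$.
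\end{ML}

The idea is to take a curve that passes near every point of $M$ and shrink it to length nearly zero. We then have to prevent families of 1-cycles from using this shortcut. We surround it with copies of the following surfaces.

\begin{reftheorem} (Liokumovich, \cite{L}) For any $\epsilon > 0$ and any $W' > 0$, there is a Riemannian 2-sphere $\Sigma$ of diameter $\epsilon$ in which every region of area $|\Sigma|/2$ has perimeter greater than $W'$.
\end{reftheorem}

The regions need not be connected. By smooth approximation, they may be any sets of finite perimeter.

\proof[Proof of Main Lemma 3] We first prepare a barrier. Take $\Sigma$ with $W' = W+2$. There is a number $\eta > 0$ so that any region with area between $|\Sigma|/2 - 2 \eta$ and $|\Sigma|/2$ can be enlarged to area exactly $|\Sigma|/2$ by adding a geodesic disk of circumference at most 1. (Cover $\Sigma$ by finitely many small disks. One of them contains a definite amount of the complement of the region, and we use a concentric disk.) Let $U$ be $\Sigma$ minus a very small disk, of area at most $2\eta$ and circumference at most 1. Then $U$ has the following property.

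\vskip3pt

$(*)$ Every region of $U$ with area between $|U|/2 - \eta$ and $|U|/2$ has perimeter greater than $W$ in the interior of $U$.

\vskip3pt

On the strip $\R \times [0,5]$ with coordinates $(t,r)$, start with the metric $\epsilon^2 (dt^2 + dr^2)$. In the interior of each square $[i,i+1] \times [1,2]$, take a connected sum with $\Sigma$. We get a smooth metric $g_1$ on the strip, of period 1 in $t$, so that each of these squares has intrinsic diameter at most $10 \epsilon$ and contains an isometric copy $U_i$ of $U$.

Let $R_i = [i,i+1] \times [1,3]$. By the relative isoperimetric inequality and the trace inequality for sets of finite perimeter, there is a constant $C_1$ with the following property.

\vskip3pt

$(**)$ If $\Omega \subset R_i$ and $|\Omega \cap U_i| \le |U|/2$, then the trace of $\Omega$ on the side $r=3$, measured with $dt$, is at most $C_1$ times the perimeter of $\Omega$ in the interior of $R_i$.

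\vskip3pt

Now we construct the metric. Let $\Gamma$ be a smooth embedded closed curve which is $\epsilon$-dense in $(M,g)$. Choose an integer $m$ so large that $|\Gamma|/m \le \min(\epsilon, 1/C_1)$, and parametrize $\Gamma$ with constant speed by $\R / m \mathbb{Z}$. On a thin tubular neighborhood of $\Gamma$, let $t$ be the parameter of the nearest point of $\Gamma$. Let $r$ be the distance to $\Gamma$, rescaled so that the tube is $\{ r \le 7 \}$. Let $\rho: M \rightarrow M$ be a smooth map which is the nearest point projection to $\Gamma$ on $\{ r \le 5 \}$, is the identity outside $\{ r \le 6 \}$, and maps each radial segment monotonically onto itself.

Choose smooth functions $\alpha(r)$ and $\beta(r)$ with values in $[0,1]$. The function $\alpha$ equals 1 on $[1,3]$ and is supported in $(0,4)$. The function $\beta$ equals 0 for $r \le 2$, and equals 1 for $r \ge 3$ and outside the tube. We define a degenerate metric $g''$ and a Riemannian metric $g'$ by
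$$g'' = \alpha \cdot (t,r)^* g_1 + \beta \cdot \rho^* g, \qquad g' = g'' + \tau g,$$
where $\tau > 0$ is small.

On $\{ r \le 5 \}$, the form $g''$ has rank at most $2 < n$. Elsewhere it equals $\rho^* g$. So $g''$ has the same volume as $g$, and the volume bound holds for small $\tau$.

To bound the diameter, we join each point to $\Gamma$ and measure the path with $g''$. From outside $\{r \le 5\}$, we follow a shortest $g$-geodesic toward $\Gamma$ until $r=5$, which costs at most $\epsilon$. From a point with $r \le 5$, we move to a point where $t$ is an integer. This costs at most $10 \epsilon$ if $1 \le r \le 2$, since $\beta = 0$ there, and at most $2 \epsilon$ otherwise. Then we move radially to $\Gamma$, which costs at most $5 \epsilon$. The curve $\Gamma$ itself has length zero. We apply this to the points of a finite $\epsilon$-net for the metric $g'' + g$. For small $\tau$, it follows that $g'$ has diameter at most $100 \epsilon$.

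It remains to bound the widths. Suppose that $T$ is a sweepout of $(M,g')$ by $k$-cycles of type $(W, \delta)$, with $\delta < \eta$. We will produce a sweepout of $(M,g)$ of type $(2W, \delta)$. For small $\delta$ this contradicts the hypothesis.

Let $D$ be the disk with polar coordinates $t \in \R / m \mathbb{Z}$ and $0 \le r \le 3$. We attach $D$ to $(M,g)$ along $\Gamma$. We define a Lipschitz map $p: M \rightarrow M \cup D$, by $p = (t,r)$ on $\{ r \le 3 \}$ and $p = \rho$ elsewhere. Write
$$p_\# T(\Delta) = T_M(\Delta) + T_D(\Delta),$$
where the two terms are the restrictions to $M$ and to the open disk. By the definition of $g'$, the $g$-mass of $T_M(\Delta)$ is at most $|T(\Delta)|$. The same bound holds for the $g_1$-mass of $T_D(\Delta)$ in $\{ 1 < r < 3 \}$. Chains of dimension at least 3 have no part in the disk, and $p_\# [M] = [M]$.

If $k \ge 2$, then $T_D(\Delta) = 0$ for every simplex of positive dimension. For a vertex $v$, the cycle $p_\# T(v)$ is the boundary of $p_\# T(\gamma)$, where $\gamma$ is an edge path from $v_0$ to $v$. So it also lies in $M$. Hence $p_\# T$ is the sweepout we want.

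Finally suppose that $k=1$. For an edge path $\gamma$ from $v_0$ to $v$, the 2-chain $T_D(\gamma)$ is a region of $D$. Its boundary in the open disk is $T_D(v)$, so its perimeter in $\{1 < r < 3\}$ is at most $W$. Consider its area in $U_i$. This area is zero for the trivial path, and it changes by at most $\delta < \eta$ when we add an edge to the path. By $(*)$, it always stays below $|U|/2$.

If two paths end at $v$, then the sum of their regions has no boundary in the open disk, so it is $0$ or $D$. It cannot be $D$, because each region covers less than half of $U_0$. So the region depends only on $v$, and we call it $\Omega(v)$. For an edge $e$ with endpoints $v, v'$, it follows that $T_D(e) = \Omega(v) + \Omega(v')$. We define
$$T'(v) = p_\# T(v) + \partial \Omega(v), \qquad T'(e) = p_\# T(e) + \Omega(v) + \Omega(v') = T_M(e),$$
and $T'(\Delta) = p_\# T(\Delta)$ for the higher simplices. Then $T'$ is a complex of 1-cycles in $M$ with $T'(v_0) = 0$. Since $q \ge 2$, we have $T'([Y]) = [M]$. The cycle $T'(v)$ is the sum of $T_M(v)$ and the trace of $\Omega(v)$ on $\Gamma$. Adding up $(**)$ over the rectangles $R_i$, we get
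$$|T'(v)| \le W + (|\Gamma|/m) C_1 W \le 2W.$$
So $T'$ is a sweepout of type $(2W, \delta)$. \endproof

\proof[Proof of Theorems 1 and 2] Let $W$ be a large number. By Proposition 4.1, there is a metric of volume at most $1/2$ with $\W_k > 2W$ for all $k$. Applying Main Lemma 3 with $\epsilon = 1/100$, we get a metric $g$ with volume and diameter at most 1 and with $\W_k(M,g) \ge W$ for all $k$. By Lemma 1.1, $\V_k(M,g) \ge W/2$. By Lemma 1.2, every continuous map $M \rightarrow \R^{n-k}$ has a fiber of Hausdorff measure at least $c(n) W$. We choose $W$ so that both bounds exceed $A$. \endproof

\end{document}
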